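# A Stretched-Exponential Lower Bound for Randomized and Quantum Sink Finding in Unique Sink Orientations

Claude

*Autonomous unpublished manuscript*

## Abstract

A unique sink orientation (USO) directs the edges of the $n$-dimensional cube so that each face has exactly one sink. Linear programming and the P-matrix linear complementarity problem reduce to finding the global sink of a USO, given an oracle that reveals the edge directions at any chosen vertex. Baligács, Disser and Mosis recently showed that randomized algorithms need $n^{\Omega(\log n)}$ queries. Their bound leaves open whether quasi-polynomially many queries suffice.

We show that they do not. Every randomized or quantum algorithm needs $2^{\widetilde\Omega(n^{1/12})}$ queries. The same bound holds for finding any vertex of out-degree below $n^{2/3}/40$, and for the number of rounds when that many queries are allowed per round.

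The construction resembles the low-congestion staircases that Brânzei, Choo and Recker used for local search. Our orientation is determined by a long sequence of independent random milestones. Once a prefix of the sequence is fixed, no vertex is likely to reveal anything beyond the next milestone. The main new ingredient is an operation that joins two staircases on the same coordinates while preserving the unique sink property.

## 1 Introduction

Unique sink orientations describe what a pivoting algorithm can see of an optimization problem. The vertices of the cube are candidate bases, the outgoing edges are the pivots that look improving, and the global sink is the solution. Such orientations arise from P-matrix linear complementarity problems [StW78] and from all linear programs [GS06]. A fast algorithm for finding the sink would apply to all of these problems at once.

Szabó and Welzl [SW01] introduced the query model for this task and gave exponential-time algorithms. For two decades the lower bounds were almost quadratic for deterministic algorithms and linear for randomized ones [SS04]. Baligács, Disser and Mosis [BDM26] have now excluded polynomial algorithms by proving a randomized lower bound of $n^{\Omega(\log n)}$. That bound is compatible with a quasi-polynomial algorithm, which would still have major consequences in optimization. This leads to the question we study:

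*Can a randomized or quantum algorithm find the sink of every USO with quasi-polynomially many queries, or at least with $2^{n^{o(1)}}$ queries?*

We prove that the answer is no. Both query complexities are therefore of the form $2^{n^{\Theta(1)}}$.

Our argument resembles the work of Brânzei, Choo and Recker [BCR24] on local search. They hide the solution at the end of a staircase through random milestones. They then bound the value of a query by congestion: given the first milestones, no vertex is likely to lie on the rest of the staircase.

In local search, a staircase can be placed on a background function without further care. A USO must have a unique sink in each of its $3^n$ faces, so a change in one place can force changes far away, where an algorithm may detect them. Most of this paper is about making these forced changes rare.

**Roadmap to the paper.** Section 2 defines the model, Section 3 states the results, and Section 4 discusses related work. Section 5 states a general lower bound for staircases of low congestion, which is proved in Appendix B. Section 6 outlines the construction, and Appendix D gives it in full. Appendix A quotes the one fact about USOs that we need. Appendix C shows how to obtain USOs from tilings.

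## 2 Model

An orientation of the cube $\{0,1\}^n$ is described by its *outmap* $s:\{0,1\}^n\to\{0,1\}^n$, where $s_i(v)=1$ if the edge at $v$ in coordinate $i$ points away from $v$. The *out-degree* of $v$ is the number of ones in $s(v)$. The orientation is a *USO* if every face has exactly one sink. Directed cycles are allowed.

The sink-finding problem is to output the vertex $v$ with $s(v)=0$, given oracle access to the outmap of a USO.

**Query complexity.** A classical query sends $v$ and receives $s(v)$. The *randomized query complexity* is the least worst-case expected number of queries of an algorithm that succeeds with probability at least $9/10$ on every USO. A quantum query applies the unitary $|v,y\rangle\mapsto|v,y\oplus s(v)\rangle$. The *quantum query complexity* is the least number of such queries that gives the same success probability. Computation between queries is free.

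**Rounds.** A *round of width $K$* consists of at most $K$ queries made in parallel. A randomized algorithm with a bounded number of rounds can be simulated by a quantum algorithm with the same number of rounds and the same width.

## 3 Our contributions

### 3.1 A lower bound for staircases of low congestion

We first state a staircase argument that does not refer to paths in a graph (Theorem 3 in Section 5). A staircase is an oracle determined by $L$ independent milestones. Its congestion bounds the chance that a fixed query sees beyond the next milestone. If the congestion is much smaller than $1/L^2$, then $L$ queries are needed, even by quantum algorithms. This step is a standard hybrid argument.

### 3.2 Lower bound for sink finding via congestion

Our main result follows from a staircase of USOs that is very long and has very low congestion.

**Theorem 1.** *The randomized and the quantum query complexity of finding the sink of an $n$-dimensional USO are both at least*
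$$2^{\Omega\left(n^{1/12}/\log^{1/4}n\right)}.$$

The previous bound for randomized algorithms was $n^{\Omega(\log n)}$ [BDM26].

**High level approach.** At each vertex of our orientation, almost all edges point toward the same value, either $0$ or $1$. A milestone is a small random sampling procedure that chooses this value so that many edges are outgoing. It works on any fixed vertex with high probability, but an algorithm that has learned its samples can defeat it.

We arrange $2^m-1$ milestones in a binary tree of height $m$. The algorithm has to learn them one at a time, from left to right. At any one vertex, only $m$ milestones are consulted. The coordinates can therefore be reused, and the dimension is polynomial in $m$.

### 3.3 Parallel algorithms and vertices of small out-degree

We derive Theorem 1 from a stronger statement about one distribution of inputs.

**Theorem 2.** *For every sufficiently large $n$ there are an integer $m=\Theta(n^{1/12}/\log^{1/4}n)$ and a distribution over $n$-dimensional USOs with the following property. A randomized or quantum algorithm that uses at most $2^m-2$ rounds of width $2^m$ outputs a vertex of out-degree less than $n^{2/3}/40$ with probability at most $4m\cdot4^{-m}$.*

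We have not optimized the exponent $1/12$, and the true exponent remains open. We do not claim that our orientations are acyclic or that they arise from complementarity problems. The theorems concern algorithms that work for every USO.

## 4 Related work

Stickney and Watson [StW78] first obtained these orientations from complementarity problems. Szabó and Welzl [SW01] gave a deterministic algorithm with $O(1.61^n)$ queries and, using a result of Rote, a randomized one with $O(1.438^n)$ queries. For acyclic USOs, Gärtner [Gä02] proved a randomized upper bound of $e^{2\sqrt n}$. Hansen and Zwick [HZ26] improved it to $e^{\sqrt{(2+o(1))n}}$. Bacon [Ba17] studied quantum approaches.

Strong lower bounds for individual algorithms have long been known. For example, Matoušek and Szabó [MS06] proved a stretched-exponential bound for Random Edge. For arbitrary deterministic algorithms, Schurr and Szabó [SS04] proved $\Omega(n^2/\log n)$. The preprint [FS26] extends that bound to randomized algorithms and gives an almost cubic deterministic bound. The $n^{\Omega(\log n)}$ bound of [BDM26] holds even for acyclic USOs, a class for which we give no improvement.

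Hidden staircases in local search go back to Aldous [Al83]. Aaronson [Aa06] analyzed them with adversary methods, and [BCR24] related them to congestion in arbitrary graphs.

### 4.1 Comparison with prior works

From [BCR24] we take our terminology, and the two proofs have a similar outline: draw random milestones, fix a prefix, and bound the probability that a given vertex lies in the tail. Their milestones are vertices, connected by a fixed system of paths. Ours are sampling procedures, connected by the join of Definition 8.

They finish with a relational adversary argument. Our congestion is small enough to use the hybrid method of [BBBV97] instead, which also covers quantum algorithms. Stage-by-stage forms of that method appear in quantum lower bounds for convex optimization [GKNS21].

Several other ingredients have precedents.

- Our tilings encode periodic cube tilings. Their correspondence with USOs was noted by Schurr and is proved in [BDW22].
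- Running a fresh instance inside a tile is the hypervertex replacement of [SS04].
- Transforming one partition into another by splitting and merging subcubes resembles reversible resolution [GHJ+22].
- Exponential shifts are a standard way to make a maximizer stable [KV05, MPX13].

The new parts are the compatible checks of Definition 6 and their use in joining two staircases.

## 5 A lower bound for staircases of low congestion

**Definition 1 (Staircase, tail, congestion).** A *staircase of length $L$* consists of:

- independent random variables $\mathbf X=(X_1,\dots,X_L)$, called *milestones*;
- an oracle $s:\{0,1\}^n\to\{0,1\}^n$ and a set of *solutions* in $\{0,1\}^n$, both determined by $\mathbf X$;
- for each $t\in\{1,\dots,L\}$, a *prediction* $s_t:\{0,1\}^n\to\{0,1\}^n$ determined by $X_1,\dots,X_t$.

The *$t$-th tail* is
$$\mathrm{Tail}_t=\{v:\ s(v)\ne s_t(v)\text{ or $v$ is a solution}\}.$$
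The staircase has *congestion at most $\delta$* if, for all $t$, all $v$ and all values of $X_1,\dots,X_{t-1}$,
$$\Pr_{X_t,\dots,X_L}[v\in\mathrm{Tail}_t]\le\delta .$$

**Theorem 3.** *Consider a staircase of length $L$ and congestion at most $\delta$. A quantum algorithm that uses at most $L-1$ rounds of width $K$ outputs a solution with probability at most $4L^2K\delta$.*

The idea is to answer round $t$ with the prediction $s_t$. The queries of round $t$ then depend only on $X_1,\dots,X_{t-1}$, so they are unlikely to meet $\mathrm{Tail}_t$.

## 6 Lower bound for sink finding via congestion

This section sketches the proof of Theorem 2. Appendices C and D contain the complete argument.

**Tilings.** We give each coordinate $i$ two *opposite* variables, $(i,0)$ and $(i,1)$. At a vertex $v$, the variable $(i,c)$ has value $v_i\oplus c$. It tells whether the edge would be outgoing if it pointed toward $c$. A *tile* fixes the values of some variables, never two opposite ones.

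We partition the space of all assignments to the variables into tiles, and give each tile a label. If a tile fixes $(i,c)$, then edge $i$ points toward $c$ at its vertices. All remaining edges point toward the label. The result is always a USO.

**Example 1.** For $n=2$, the four tiles $\{z: z(1,0)=a,\ z(2,a)=a'\}$ with $a,a'\in\{0,1\}$ give the Klee–Minty outmap $s(v)=(v_1,v_1\oplus v_2)$.

**Heavy planes.** We index the coordinates by $\mathbb F_q^3$. The variables $(i,0)$ are divided into parallel planes, and the variables $(i,1)$ into planes in another direction. At every vertex, some plane has at least half of its variables equal to one.

A tile receives the label $c$ only if a plane of variables $(i,c)$ is known to contain many ones. Its vertices then have large out-degree. Other tiles receive the label $\bot$, and the algorithm must find one of them.

**Milestones.** A milestone samples all the planes, selects a few that look heaviest, and reads those to confirm. It *accepts* if it confirms a heavy plane. The variables it reads are opposite to only a small fraction of any plane or sample. Other milestones can therefore work around them.

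**The join.** We combine a left staircase, a new milestone $X$ and a right staircase. Where $X$ rejects, we use the right staircase on the coordinates that $X$ leaves available. Where $X$ accepts, we would like to show the left staircase and no trace of $X$.

The obstacle is that a left tile and $X$ may fix opposite variables. To get around it, we store a short *route* of tilings with each staircase, leading from the trivial tiling to the final one. Each step involves few variables at any point.

Before each step of the left route, we repeat the check of $X$. The repeated check avoids the opposites of the variables in that step and asks for a slightly larger margin. Points that fail the check keep their current tile, and the others take the step. The last check reads only variables that agree with the left label, so it leaves the orientation unchanged. Each join lengthens the route by four steps.

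**Bounding the congestion.** The threshold for a heavy plane decreases slightly with the height in the tree. If the left staircase has confirmed a heavy plane, then a fresh $X$ passes all of its checks except with probability $2^{-5m}$. In that case the vertex reveals nothing about $X$ or the right staircase. Summing over the $m$ levels gives congestion at most $m2^{-5m}$.

**Wrapping up.** One step changes an average by $O(m^2/q)$, and a route has $O(m)$ steps. The total change, with a logarithmic factor to spare, must fit in a gap of order $1/m$ between thresholds. Thus $q=\Theta(m^4\log m)$ suffices, and $n=\widetilde\Theta(m^{12})$. We then apply Theorem 3 with $L=2^m-1$.

## Appendix A. Theorems from prior work

**Lemma 1 ([SW01]).** *A map $s:\{0,1\}^n\to\{0,1\}^n$ is the outmap of a USO if and only if, for all $u\ne v$, there is a coordinate $i$ with $u_i\ne v_i$ and $s_i(u)\ne s_i(v)$.*

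## Appendix B. Proof of the staircase lower bound

*Proof of Theorem 3.* We may assume that the algorithm makes exactly $L-1$ rounds of exactly $K$ queries, and that it obtains its output by measuring the first query register. Let $W_0,\dots,W_{L-1}$ be its input-independent unitaries. Let $O$ be a round of queries to $s$, and let $O_t$ be a round of queries to $s_t$. Define
$$\phi_1=\psi_1=W_0|0\rangle,\qquad \phi_{t+1}=W_tO\phi_t,\qquad \psi_{t+1}=W_tO_t\psi_t .$$
The final state of the algorithm is $\phi_L$.

Let $\Pi_t$ project onto the basis states in which some query register holds an element of $\mathrm{Tail}_t$. The operators $O$ and $O_t$ agree on all other basis states. Hence
$$\|\phi_{t+1}-\psi_{t+1}\|\le\|\phi_t-\psi_t\|+2\|\Pi_t\psi_t\| .$$
Every solution lies in $\mathrm{Tail}_L$. For fixed $\mathbf X$, the success probability is therefore at most
$$\|\Pi_L\phi_L\|^2\le\Big(2\sum_{t=1}^L\|\Pi_t\psi_t\|\Big)^2\le4L\sum_{t=1}^L\|\Pi_t\psi_t\|^2 .$$

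The state $\psi_t$ is determined by $X_1,\dots,X_{t-1}$. Given these milestones, a union bound shows that each basis state lies in the range of $\Pi_t$ with probability at most $K\delta$. Thus $\mathbb E\|\Pi_t\psi_t\|^2\le K\delta$. Taking expectations in the last display proves the theorem. ∎

## Appendix C. Labelled tilings give unique sink orientations

Let $I$ be a finite set of coordinates. A *variable* is a pair $(i,c)\in I\times\{0,1\}$, and $c$ is its *type*. Its *opposite* is $\overline{(i,c)}=(i,1-c)$. For a set $S$ of variables, $\overline S$ denotes the set of their opposites.

Let $\mathcal Z=\{0,1\}^{I\times\{0,1\}}$, and call its elements *points*. A vertex $v\in\{0,1\}^I$ corresponds to the point $z^v$ with $z^v(i,c)=v_i\oplus c$.

**Definition 2 (Tile, tiling).** For a point $z$ and a set $S$ of variables, $[z]_S$ is the subcube of points that agree with $z$ on $S$. Its *support* is $\operatorname{supp}[z]_S=S$. It is a *tile* if $S\cap\overline S=\emptyset$. A *tiling* $T$ is a partition of $\mathcal Z$ into tiles, and $T(z)$ denotes the tile that contains $z$.

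**Definition 3 (Label, view).** A *label* for a tiling $T$ is a map $\ell:\mathcal Z\to\{0,1,\bot\}$ that is constant on each tile. It determines a vector $p(z)\in\{0,1\}^I$ as follows.

- If $(i,c)\in\operatorname{supp}T(z)$ for some $c$, then $p_i(z)=c$.
- Otherwise, $p_i(z)=\ell(z)$ if $\ell(z)\ne\bot$, and $p_i(z)=0$ if $\ell(z)=\bot$.

The *view* at $z$ is the pair $(\ell(z),p(z))$.

**Lemma 2.** *For every labelled tiling, $s(v)=v\oplus p(z^v)$ is the outmap of a USO.*

*Proof.* Let $u\ne v$. By Lemma 1, it suffices to find $i$ with $u_i\ne v_i$ and $p_i(z^u)=p_i(z^v)$.

If $z^u$ and $z^v$ lie in the same tile, then $p(z^u)=p(z^v)$, and any coordinate with $u_i\ne v_i$ works. Otherwise their tiles are disjoint subcubes, so the two tiles fix some variable $(i,c)$ to different values. Then $u_i\ne v_i$ and $p_i(z^u)=p_i(z^v)=c$. ∎

## Appendix D. Lower bound for sink finding via congestion

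We define the construction in Section D.1 and prove Theorems 2 and 1 in Section D.2. The lemmas used there are proved in Section D.3.

### D.1 Basic definitions

**Parameters.** Let $n$ be sufficiently large. By Bertrand's postulate, there is a prime $q$ with $n^{1/3}/2\le q\le n^{1/3}$. Set
$$m=\left\lfloor\Big(\frac q{10^6\ln q}\Big)^{1/4}\right\rfloor,\qquad b=5m,\qquad \gamma=\frac1{5m},\qquad \theta_j=\frac25-j\gamma\quad(0\le j\le m),$$
$$\eta=\frac{16bm}q,\qquad \beta=\frac{4b}q,\qquad \mu=\frac\gamma{8\ln q}.$$
Then $m=\Theta(n^{1/12}/\log^{1/4}n)$ and $\theta_m=1/5$. Since $q\ge10^6m^4\ln q$, we have
$$4m\eta\le\frac\gamma4,\qquad m\beta\le\frac1{10},\qquad \frac{256}{q\gamma^4}+\frac1q+\frac{8m\eta}\mu\le\frac12. \tag{1}$$
The three terms in the last sum equal $160000\,m^4/q$, $1/q$ and $25600\,m^4\ln q/q$.

We take $I=\mathbb F_q^3$ and write coordinates as $i=(i_0,i_1,i_2)$.

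**Definition 4 (Planes, probes, thin sets).** A *plane of type $c$* is a set
$$\{(i,c): i_c=a\},\qquad a\in\mathbb F_q .$$
A *probe of type $c$* is a set
$$\{(i,c):\ i_2=c\,(i_0+i_1)^4+f(i_0+i_1)\},$$
where $f\in\mathbb F_q[x]$ has degree at most $3$. A set of variables is *$w$-thin* if it is covered by $w$ sets, each of which is a plane or a probe of either type. It is *admissible* if it is $4b(m-1)$-thin.

For a point $z$ and sets $A,R$ of variables with $A\neq\emptyset$, define the average and the *masked* average
$$\operatorname{avg}_z(A)=\frac1{|A|}\sum_{x\in A}z(x),\qquad \operatorname{avg}_z(A\mid R)=\frac1{|A|}\sum_{x\in A\setminus\overline R}z(x).$$
The *load* of a plane $H$ at $z$ is $\operatorname{avg}_z(H)$.

**Definition 5 (Milestone).** A *trial $\tau$ of type $c$* consists of a probe $B_\tau$ of type $c$ and a shift $\xi_\tau(H)\ge0$ for each plane $H$ of type $c$. A *milestone* is a list of $2b$ trials, $b$ of each type. We write $Q$ for the union of its $2b$ probes.

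In a *random* milestone, the polynomial of each probe is uniform, each shift is exponential with mean $\mu$, and all these choices are independent.

**Definition 6 (Check).** Fix a milestone and a threshold $\theta$. Let $C\subseteq\{0,1\}$, let $R$ be admissible, and let $k\ge0$ be an integer. The procedure $\mathrm{Check}(C,R,k)$ uses the trials whose type is in $C$. It reads variables of a point $z$ in two phases.

1. For each trial $\tau$ in use, read $B_\tau\setminus\overline{R\cup Q}$. Give each plane $H$ of the same type as $\tau$ the *score*
$$\operatorname{avg}_z(H\cap B_\tau\mid R\cup Q)+\xi_\tau(H).$$
The *leader* $H_\tau$ is the plane with the highest score, with ties broken in a fixed order. The trial is *clear* if the score of its leader exceeds every other score by more than $2(k+1)\eta$. Let $\Lambda$ be the union of the leaders of all trials in use, clear or not.

2. For each clear trial $\tau$, read $H_\tau\setminus\overline{R\cup Q\cup\Lambda}$. A clear trial *fires* if
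$$\operatorname{avg}_z(H_\tau\mid R\cup Q\cup\Lambda)\ge\theta+k\eta .$$

The check *accepts* if some trial fires. The set $Q$ always contains all $2b$ probes, whatever $C$ is. If $C=\emptyset$, the check reads nothing and rejects.

Three facts are immediate. A check reads no variable of $\overline R$. It reads only variables whose type is in $C$. If a trial of type $c$ fires, then some plane of type $c$ has load at least $\theta$.

**Definition 7 (Route).** Let $R$ map points to sets of variables. We say that $R$ *links* two tilings $T$ and $T'$ if it is constant on every tile of $T$ and on every tile of $T'$, and
$$R(z)\supseteq\operatorname{supp}T(z)\cup\operatorname{supp}T'(z)\qquad\text{for all }z.$$
The set $R(z)$ may contain opposite variables.

A *$j$-route* consists of tilings $T_0,\dots,T_{4j}$, maps $R_1,\dots,R_{4j}$ and a label $\ell$ for $T_{4j}$, subject to three conditions:

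1. $T_0=\{\mathcal Z\}$.
2. Each $R_k$ links $T_{k-1}$ and $T_k$, and its values are $4bj$-thin.
3. If $\ell(z)=c\ne\bot$, then some plane of type $c$ has load at least $\theta_j$ at $z$.

The view of a route is the view of $(T_{4j},\ell)$. The *trivial route* is the $0$-route with $\ell\equiv\bot$.

**Definition 8 (Join).** Let $0\le j<m$ and $D=4j$. Let $\mathcal A=(T_k,R_k,\ell)$ and $\mathcal A'=(T'_k,R'_k,\ell')$ be $j$-routes, and let $X$ be a milestone. Put $R_0(z)=\emptyset$. All checks below use the milestone $X$ and the threshold $\theta_{j+1}$. We define $\mathrm{Join}(\mathcal A,X,\mathcal A')=(T^*_k,R^*_k,\ell^*)$ in six steps.

**(a) The checks.** For $0\le k\le D$, *check $k$ at $z$* is the run of $\mathrm{Check}(\{0,1\},R_k(z),k)$ on $z$. *Check $D+1$ at $z$* is the run of $\mathrm{Check}(\{\ell(z)\}\setminus\{\bot\},R_D(z),D+1)$ on $z$.

For $0\le k\le D+1$, we use the following notation.

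- $F_k(z)$ is the subcube through $z$ supported on the variables that check $k$ reads in phase 1.
- $G_k(z)$ is the subcube through $z$ supported on all the variables that check $k$ reads.
- $\Lambda_k(z)$ is the union of the leaders in check $k$.
- $U_k$ is the set of points at which check $k$ accepts.

Put $U_{D+2}=U_{D+1}$. For $z\in U_0$, let $\kappa(z)$ be the largest $k\le D+2$ with $z\in U_k$.

**(b) Tiles from the left route.** Define
$$\begin{aligned}
P_k(z)&=T_k(z)\cap G_k(z)\cap G_{k+1}(z)&&(0\le k\le D),\\
P_{D+1}(z)&=T_D(z)\cap F_D(z)\cap G_{D+1}(z),\\
P_{D+2}(z)&=T_D(z)\cap G_{D+1}(z).
\end{aligned}$$
The last two lines forget check $D$, one phase at a time. The corresponding links are
$$\begin{aligned}
S_k(z)&=R_k(z)\cup Q\cup\Lambda_k(z)&&(1\le k\le D),\\
S_{D+1}(z)&=R_D(z)\cup Q\cup\Lambda_D(z),\\
S_{D+2}(z)&=R_D(z)\cup Q\cup\Lambda_{D+1}(z).
\end{aligned}$$

**(c) Tiles from the right route.** Let $E(z)=\operatorname{supp}G_0(z)$. Let $\hat z$ be the point obtained from $z$ by setting all variables of $\overline{E(z)}$ to zero. For $0\le k\le D$, define
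$$N_k(z)=\{y\in G_0(z):\ \hat y\in T'_k(\hat z)\}.$$

**(d) The tilings.** Let $T^*_0(z)=\mathcal Z$ and $T^*_1(z)=F_0(z)$. For $0\le k\le D+2$, let
$$T^*_{k+2}(z)=\begin{cases}P_{\min(k,\kappa(z))}(z)&\text{if }z\in U_0,\\ N_{\min(k,D)}(z)&\text{if }z\notin U_0.\end{cases}$$

**(e) The links.** Let $R^*_1(z)=Q$ and $R^*_2(z)=Q\cup\Lambda_0(z)$. For $1\le k\le D+2$, let
$$R^*_{k+2}(z)=\begin{cases}S_k(z)&\text{if }z\in U_k,\\ E(z)\cup R'_k(\hat z)&\text{if }z\notin U_0\text{ and }k\le D,\\ \operatorname{supp}T^*_{k+1}(z)&\text{otherwise.}\end{cases}$$

**(f) The label.** Let
$$\ell^*(z)=\begin{cases}\ell(z)&\text{if }z\in U_{D+1},\\ \text{the type of the first trial that fires in check }\kappa(z)&\text{if }z\in U_0\setminus U_{D+1},\\ \ell'(\hat z)&\text{if }z\notin U_0.\end{cases}$$

Lemma 6 shows that $U_0\supseteq U_1\supseteq\dots\supseteq U_{D+2}$, so the cases above do not overlap. It also shows that the join is a $(j+1)$-route.

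**Definition 9 (Route of a sequence of milestones).** The route of the empty sequence is the trivial route. For $0\le j<m$ and $h=2^j$, let
$$\mathcal A(X_1,\dots,X_{2h-1})=\mathrm{Join}\big(\mathcal A(X_1,\dots,X_{h-1}),\ X_h,\ \mathcal A(X_{h+1},\dots,X_{2h-1})\big).$$

All these objects depend on the shifts through finitely many linear inequalities, so every event considered below is measurable.

### D.2 Proof of the lower bound

*Proof of Theorem 2.* Let $L=2^m-1$, and draw independent random milestones $X_1,\dots,X_L$.

**The distribution.** By Lemma 6, $\mathcal A(X_1,\dots,X_L)$ is an $m$-route. Let $(\ell,p)$ be its view. Write a vertex of the $n$-cube as $(v,u)$, where $v\in\{0,1\}^I$ and $u\in\{0,1\}^{n-q^3}$. Define
$$s(v,u)=\big(v\oplus p(z^v),\ u\big).$$
This map satisfies the condition of Lemma 1. For two vertices with different $v$, the condition follows from Lemma 2. For two vertices with the same $v$, it holds in any coordinate where they differ. Hence $s$ is a USO for every choice of milestones.

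**The solutions.** Call a vertex a solution if its out-degree is less than $n^{2/3}/40$. This number is at most $q^2/10$. By Lemma 9, every solution $(v,u)$ has $\ell(z^v)=\bot$.

**The predictions.** Let $\pi_{m,t}$ be the function from Lemma 8. Define $s_t(v,u)=(v\oplus\tilde p,u)$, where $\tilde p$ is the second component of $\pi_{m,t}(X_1,\dots,X_t;z^v)$.

**Bounding the congestion.** Exactly half of the variables equal one at $z^v$, and the $2q$ planes partition the variables. So some plane has load at least $1/2$. By (1), this is at least $2/5+m\beta$.

Fix $t$ and $X_1,\dots,X_{t-1}$. By Lemma 8, the view at $z^v$ equals $\pi_{m,t}(X_1,\dots,X_t;z^v)$ except with probability at most $m2^{-b}$. When equality holds, $s(v,u)=s_t(v,u)$ and $\ell(z^v)\ne\bot$, so $(v,u)\notin\mathrm{Tail}_t$. The congestion is therefore at most $m2^{-5m}$.

**Combining the bounds.** Theorem 3 with $K=2^m$ bounds the success probability by
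$$4\cdot2^{2m}\cdot2^m\cdot m2^{-5m}=4m\cdot4^{-m}.$$
This proves Theorem 2. ∎

*Proof of Theorem 1.* The sink has out-degree zero, and $4m\cdot4^{-m}\le1/10$ for large $n$. The quantum bound follows directly from Theorem 2.

Now consider a randomized algorithm with success probability at least $9/10$. If we stop it after $2^m-2$ queries, it succeeds on our distribution with probability at most $1/10$. So it makes at least $2^m-1$ queries with probability at least $4/5$. On some input, its expected number of queries is therefore at least $\frac45(2^m-1)$. ∎

### D.3 Helper lemmas

The first lemma says that masking by a thin set has little effect.

**Lemma 3.** *Let $H$ be a plane and $B$ a probe of the same type, and let $R$ be $w$-thin. Then*
$$|H|=q^2,\qquad|H\cap B|=q,\qquad|H\cap\overline R|\le wq,\qquad|H\cap B\cap\overline R|\le4w .$$
*In particular, if $w\le4bm$ and $A\in\{H,H\cap B\}$, then for every point $z$,*
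$$\operatorname{avg}_z(A)-\eta\le\operatorname{avg}_z(A\mid R)\le\operatorname{avg}_z(A).\tag{2}$$

*Proof.* Let $c$ be the type of $H$. The plane fixes $i_c$, and the probe determines $i_2$ from $i_0$ and $i_1$. This gives the two equalities.

For the inequalities, it suffices to treat the case where $R$ is a single plane or probe. If $R$ has type $c$, then $\overline R$ misses $H$. If $R$ is a plane of type $1-c$, then $H\cap\overline R$ fixes $i_0$ and $i_1$. It has $q$ elements, and exactly one of them is in $B$.

Finally, let $R$ be a probe of type $1-c$. Then $H\cap\overline R$ has one element for each value of $x=i_0+i_1$. Let $f$ and $f'$ be the polynomials of $B$ and $R$. The element with a given value of $x$ lies in $B$ only if
$$(2c-1)x^4+f(x)-f'(x)=0 .$$
This polynomial has degree $4$, so it has at most $4$ roots.

Masking thus removes at most a $4w/q$ fraction of $A$, and (2) follows. ∎

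If $R$ is admissible, then $R\cup Q\cup\Lambda$ is $4bm$-thin. Hence (2) applies to every average that a check computes.

**Lemma 4.** *Fix a milestone, a threshold and a point $z$. Let $\rho$ be the run of $\mathrm{Check}(\{0,1\},R,k)$ on $z$, and let $\Lambda$ be the union of its leaders. Let $\rho'$ be the run of any $\mathrm{Check}(C,R',k')$ on $z$. Then:*

*(a) Every variable read by $\rho'$ lies in $Q\cup\Lambda$.*

*(b) The variables read by $\rho$ and $\rho'$ together contain no opposite pair.*

*(c) If $k'>k$ and $\rho'$ accepts, then $\rho$ accepts.*

*Proof.* By (2), each score in $\rho'$ differs by at most $\eta$ from the corresponding score in $\rho$. Suppose a trial is clear in $\rho'$, with leader $H$. Then in $\rho$, the score of $H$ exceeds every other score by more than
$$2(k'+1)\eta-2\eta=2k'\eta\ge0 .$$
So $H$ is also the leader of this trial in $\rho$. Hence everything that $\rho'$ reads in phase 2 lies in $\Lambda$. Everything it reads in phase 1 lies in $Q$. This proves (a).

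For (b), suppose that both $x$ and $\overline x$ are read. Neither run reads a variable of $\overline Q$, so neither $x$ nor $\overline x$ is in $Q$. Both are therefore read in phase 2. In that phase, a run reads only within its leaders and avoids their opposites. So one run cannot read both variables. We may then assume that $\rho'$ reads $x$ and $\rho$ reads $\overline x$. But $x\in\Lambda$ by (a), and $\rho$ avoids $\overline\Lambda$ in phase 2. This is a contradiction.

For (c), take a trial that fires in $\rho'$, with leader $H$. In $\rho$ it has the same leader, with a lead of more than $2k'\eta\ge2(k+1)\eta$. So it is clear in $\rho$. The load of $H$ is at least $\theta+k'\eta$. By (2), the masked average of $H$ in $\rho$ is at least $\theta+(k'-1)\eta\ge\theta+k\eta$. Thus the trial fires in $\rho$. ∎

**Lemma 5.** *Fix a point $z$, a threshold $\theta$, an admissible set $R$, an integer $0\le k\le4m-2$ and a set $C\subseteq\{0,1\}$. Suppose that some plane of type $c\in C$ has load at least $\theta+\gamma$ at $z$. Then, for a random milestone, $\mathrm{Check}(C,R,k)$ accepts $z$ with probability at least $1-2^{-b}$.*

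*Proof.* For a trial $\tau$ of type $c$, define the unmasked scores $\sigma(H)=\operatorname{avg}_z(H\cap B_\tau)+\xi_\tau(H)$. Call the trial *good* if:

1. $|\operatorname{avg}_z(H\cap B_\tau)-\operatorname{avg}_z(H)|\le\gamma/4$ for every plane $H$ of type $c$;
2. all its shifts are at most $\gamma/4$;
3. its largest unmasked score exceeds all the others by more than $8m\eta$.

Whether a trial is good depends only on that trial, so these events are independent for the $b$ trials of type $c$. It suffices to show that a good trial fires, and that each trial is good with probability at least $1/2$.

*A good trial fires.* Let $H$ maximize $\sigma$. By (2) and condition 3, its masked score leads by more than $(8m-1)\eta\ge2(k+1)\eta$. So the trial is clear and $H$ is its leader. Let $H^*$ be the plane in the hypothesis. Conditions 1 and 2 give
$$\operatorname{avg}_z(H)\ge\sigma(H)-\frac\gamma2\ge\sigma(H^*)-\frac\gamma2\ge\operatorname{avg}_z(H^*)-\frac{3\gamma}4\ge\theta+\frac\gamma4 .$$
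By (1) and (2), the masked average of $H$ is at least $\theta+(4m-1)\eta$. So the trial fires.

*Condition 1.* Fix $H$. For each value $x$ of $i_0+i_1$, the probe selects one of the $q$ variables of $H$ with that value. The values of a uniform polynomial of degree at most $3$ are uniform and $4$-wise independent. Hence $q\operatorname{avg}_z(H\cap B_\tau)$ is a sum of $q$ Bernoulli variables that are $4$-wise independent, and its mean is $q\operatorname{avg}_z(H)$.

The fourth central moment of this sum is at most $q+3q^2/16\le q^2$. By Markov's inequality, the condition fails for $H$ with probability at most $256/(q^2\gamma^4)$. It fails for some plane with probability at most $256/(q\gamma^4)$.

*Condition 2.* It fails with probability at most $qe^{-\gamma/(4\mu)}=1/q$.

*Condition 3.* Put $d=8m\eta$. An exponential variable $\xi$ of mean $\mu$ satisfies
$$\Pr[\xi>a+d]\ge e^{-d/\mu}\Pr[\xi\ge a]\qquad\text{for every real }a.$$
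Apply this to $\xi_\tau(H)$, conditioned on the probe and on the other shifts. We obtain
$$\Pr[H\text{ leads by more than }d]\ge e^{-d/\mu}\Pr[H\text{ maximizes }\sigma].$$
The events on the left are disjoint for different $H$, and the events on the right cover all outcomes. Summing over $H$ shows that condition 3 holds with probability at least $e^{-d/\mu}\ge1-8m\eta/\mu$.

By (1), the three failure probabilities sum to at most $1/2$. ∎

The next lemma is the main structural step. It holds for every milestone.

**Lemma 6.** *In Definition 8, $U_0\supseteq U_1\supseteq\dots\supseteq U_{D+2}$, and $\mathrm{Join}(\mathcal A,X,\mathcal A')$ is a $(j+1)$-route.*

*Proof.* Since $j\le m-1$, every set $R_k(z)$ is admissible. For $0\le k\le D$, Lemma 4(c) applied to checks $k$ and $k+1$ at $z$ gives $U_{k+1}\subseteq U_k$.

We use the following observation throughout. Suppose that check $k$ has the same parameters at $y$ and at $z$. If $y\in F_k(z)$, then $F_k(y)=F_k(z)$ and $\Lambda_k(y)=\Lambda_k(z)$. If $y\in G_k(z)$, then the two runs are identical.

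**Step 1: each $P_k$ is a tiling.** Let $0\le k\le D$. By Definition 7, the parameters of checks $k$ and $k+1$ are constant on each tile of $T_k$. By the observation, $y\in P_k(z)$ implies $P_k(y)=P_k(z)$. So the subcubes $P_k(z)$ partition $\mathcal Z$, and both $U_k$ and $U_{k+1}$ are unions of them.

The support of $T_k(z)$ contains no opposite pair. It lies in the parameter $R$ of both checks, so neither check reads the opposite of one of its variables. By Lemma 4(b), the variables read by the two checks contain no opposite pair either. Hence $P_k(z)$ is a tile.

The observation also shows that $P_{D+1}$ and $P_{D+2}$ are partitions, and that $U_{D+1}$ is a union of parts of each. Their supports at $z$ lie in $\operatorname{supp}P_D(z)$, so they are tilings.

Consequently, for $1\le k\le D+2$, the set $U_k$ is a union of tiles of $P_{k-1}$ and also a union of tiles of $P_k$.

**Step 2: $S_k$ links $P_{k-1}$ and $P_k$.** There are three cases.

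- Let $1\le k\le D$. The map $R_k$ is constant on $P_{k-1}(z)$ and on $P_k(z)$, and both tiles lie in $G_k(z)$. So $\Lambda_k$ and $S_k$ are constant on both. The supports of $T_{k-1}(z)$ and $T_k(z)$ lie in $R_k(z)$. By Lemma 4(a), the variables read by checks $k-1$, $k$ and $k+1$ lie in $Q\cup\Lambda_k(z)$.
- Let $k=D+1$. Both tiles lie in $T_D(z)\cap F_D(z)$, on which $R_D$ and $\Lambda_D$ are constant. By Lemma 4(a), their supports lie in $R_D(z)\cup Q\cup\Lambda_D(z)$.
- Let $k=D+2$. Both tiles lie in $T_D(z)\cap G_{D+1}(z)$, on which $R_D$ and $\Lambda_{D+1}$ are constant. Their supports lie in $S_{D+2}(z)$, because $\operatorname{supp}F_D(z)\subseteq Q$ and $\operatorname{supp}G_{D+1}(z)\subseteq Q\cup\Lambda_{D+1}(z)$.

**Step 3: the tiles $N_k$.** Check $0$ has the same parameters everywhere. By the observation and Lemma 4(b), $F_0$ and $G_0$ are tilings, and $U_0$ is a union of tiles of $G_0$.

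The set $E$ is constant on $G_0(z)$. Therefore $N_k(z)$ is the subcube through $z$ with support
$$E(z)\ \cup\ \big(\operatorname{supp}T'_k(\hat z)\setminus\overline{E(z)}\big).\tag{3}$$
This set has no opposite pair. Within $G_0(z)$, the sets $N_k(y)$ are the preimages of the tiles of $T'_k$ under $y\mapsto\hat y$. So they partition $G_0(z)$.

For $1\le k\le D$, the map $R'_k$ links $T'_{k-1}$ and $T'_k$. It follows that $z\mapsto E(z)\cup R'_k(\hat z)$ links $N_{k-1}$ and $N_k$.

**Step 4: each $T^*_k$ is a tiling.** This is already known for $T^*_0$ and $T^*_1$. For $0\le k\le D+2$, split $\mathcal Z$ into the regions
$$\mathcal Z\setminus U_0,\qquad U_r\setminus U_{r+1}\ \ (0\le r<k),\qquad U_k .$$
On these regions, $T^*_{k+2}$ uses $N_{\min(k,D)}$, $P_r$ and $P_k$, respectively. By Steps 1 and 3, each region is a union of tiles of the tiling used on it. So $T^*_{k+2}$ is a tiling. The last index is $D+4=4(j+1)$, as required.

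**Step 5: the links.** The constant map $Q$ links $T^*_0$ and $T^*_1=F_0$. The tile $T^*_2(z)$ is either $G_0(z)\cap G_1(z)$ or $G_0(z)$. In both cases it lies in $F_0(z)$, and by Lemma 4(a) its support lies in $Q\cup\Lambda_0(z)$. So $R^*_2$ links $T^*_1$ and $T^*_2$.

Let $1\le k\le D+2$, and compare $T^*_{k+1}$ with $T^*_{k+2}$.

- On $U_k$ they are $P_{k-1}$ and $P_k$, and Step 2 applies.
- Outside $U_0$, if $k\le D$, they are $N_{k-1}$ and $N_k$, and Step 3 applies.
- At all other points they have the same tile, whose support serves as the link.

Each of these regions is a union of tiles in both tilings. Hence $R^*_{k+2}$ links them.

The sets $Q\cup\Lambda_k(z)$ and $E(z)$ are $4b$-thin. So $R^*_1(z)$, $R^*_2(z)$ and the links in the first two cases are $4b(j+1)$-thin. In the third case the link is contained in $R^*_{k+1}(z)$, which is $4b(j+1)$-thin by induction on $k$.

**Step 6: the label.** We verify in each case that $\ell^*$ is constant on the final tile and satisfies condition 3 of Definition 7.

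- On $U_{D+1}$, the final tile lies in $T_D(z)$, where $\ell$ is constant. The condition is inherited from $\mathcal A$, since $\theta_j\ge\theta_{j+1}$.
- On $U_0\setminus U_{D+1}$, the final tile is $P_{\kappa(z)}(z)$, on which the run of check $\kappa(z)$ is constant. The trial that fires provides a plane of its type with load at least $\theta_{j+1}$.
- Outside $U_0$, the final tile is $N_D(z)$, on which $y\mapsto\ell'(\hat y)$ is constant. The condition is inherited from $\mathcal A'$, since each load at $z$ is at least the corresponding load at $\hat z$. ∎

**Lemma 7.** *In Definition 8, the set $U_0$ and the maps $z\mapsto E(z)$ and $z\mapsto\hat z$ are determined by $X$. Moreover:*

*(a) If $z\in U_{D+1}$, the join and $\mathcal A$ have the same view at $z$.*

*(b) If $z\in U_0$, then $\ell^*(z)\ne\bot$, and the view of the join at $z$ does not depend on $\mathcal A'$.*

*(c) If $z\notin U_0$, the view of the join at $z$ is obtained from the view of $\mathcal A'$ at $\hat z$ by setting $p_i=c$ for every $(i,c)\in E(z)$.*

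*Proof.* The first sentence holds because the parameters of check $0$ do not involve either route.

For (a), check $D+1$ accepts, so $\ell(z)=c$ for some $c\ne\bot$. The final tile is $T_D(z)\cap G_{D+1}(z)$, and its label is $c$. Consider a variable that is in its support but not in $\operatorname{supp}T_D(z)$. Check $D+1$ reads only variables of type $c$, so this variable has the form $(i,c)$. Its opposite is not in $\operatorname{supp}T_D(z)$ either, since the final tile contains no opposite pair. So $\mathcal A$ already had $p_i(z)=\ell(z)=c$, and the two views agree.

For (b), the tiles and labels on $U_0$ are defined without reference to $\mathcal A'$. The label is not $\bot$ on $U_{D+1}$, as just shown. On the rest of $U_0$ it is the type of a trial.

Part (c) follows from $\ell^*(z)=\ell'(\hat z)$ and from (3) with $k=D$. ∎

We can now bound the probability that a point sees beyond the next milestone.

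**Lemma 8.** *For $0\le j\le m$ and $1\le t\le2^j-1$, there is a function $\pi_{j,t}(X_1,\dots,X_t;z)$ with values in $\{0,1\}\times\{0,1\}^I$ and the following property.*

*Fix $X_1,\dots,X_{t-1}$ and a point $z$ at which some plane has load at least $2/5+j\beta$. Let $X_t,\dots,X_{2^j-1}$ be independent random milestones. Then the view of $\mathcal A(X_1,\dots,X_{2^j-1})$ at $z$ differs from $\pi_{j,t}(X_1,\dots,X_t;z)$ with probability at most $j2^{-b}$.*

*Proof.* We use induction on $j$. For $j=0$ there is nothing to prove. Assume the claim for some $j<m$, and put $h=2^j$. Consider $\mathrm{Join}(\mathcal A,X_h,\mathcal A')$, where
$$\mathcal A=\mathcal A(X_1,\dots,X_{h-1}),\qquad\mathcal A'=\mathcal A(X_{h+1},\dots,X_{2h-1}).$$
Let $z$ have a plane of load at least $2/5+(j+1)\beta$.

**Case 1: $t<h$.** Put $\pi_{j+1,t}=\pi_{j,t}$. By induction, the view of $\mathcal A$ at $z$ equals this prediction except with probability at most $j2^{-b}$.

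Condition on any values of $X_1,\dots,X_{h-1}$ for which it does. Then $\ell(z)=c$ for some $c\ne\bot$. So some plane of type $c$ has load at least $\theta_j=\theta_{j+1}+\gamma$. The parameters of check $D+1$ at $z$ are now fixed, while $X_h$ is still random. Also $D+1\le4m-3$.

By Lemma 5, $z\in U_{D+1}$ except with probability at most $2^{-b}$. In that event, Lemma 7(a) shows that the join has the same view as $\mathcal A$. The total error probability is at most $(j+1)2^{-b}$.

**Case 2: $t=h$.** If $z\in U_0$, let $\pi_{j+1,h}$ be the view of the join at $z$. By Lemma 7(b), this view is determined by $X_1,\dots,X_h$, and its label is not $\bot$. If $z\notin U_0$, let $\pi_{j+1,h}$ be a fixed element of $\{0,1\}\times\{0,1\}^I$.

Some plane has load at least $2/5\ge\theta_{j+1}+\gamma$. By Lemma 5 applied to check $0$, we have $z\in U_0$ except with probability at most $2^{-b}$.

**Case 3: $t>h$.** Now $X_1,\dots,X_h$ are fixed, and so are $U_0$, $E(z)$ and $\hat z$. If $z\in U_0$, predict the view as in Case 2. This prediction is always correct.

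If $z\notin U_0$, take $\pi_{j,t-h}(X_{h+1},\dots,X_t;\hat z)$ and modify it as in Lemma 7(c). The set $E(z)$ is $4b$-thin. By Lemma 3, passing from $z$ to $\hat z$ lowers each load by at most $4b/q=\beta$. So $\hat z$ has a plane of load at least $2/5+j\beta$. The induction hypothesis for $\mathcal A'$ and Lemma 7(c) bound the error probability by $j2^{-b}$. ∎

**Lemma 9.** *Let $(\ell,p)$ be the view of an $m$-route. If $\ell(z^v)\ne\bot$, then $v\oplus p(z^v)$ has at least $q^2/10$ ones.*

*Proof.* Let $c=\ell(z^v)$. Some plane $H$ of type $c$ has load at least $\theta_m=1/5$. So $v_i\ne c$ for at least $q^2/5$ variables $(i,c)\in H$.

Let $S$ be the support of the final tile at $z^v$. We have $p_i(z^v)=c$ unless $(i,c)\in\overline S$. The set $S$ is $4bm$-thin, so Lemma 3 and (1) give
$$|H\cap\overline S|\le4bmq=m\beta q^2\le q^2/10 .$$
Hence $v_i\ne p_i(z^v)$ for at least $q^2/10$ coordinates $i$. ∎
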